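\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\cg}{\mathcal{G}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cn}{\mathcal{N}}
\newcommand{\cs}{\mathcal{S}}

\begin{document}

\title[Superrigidity for ample subgroups]{Measure Equivalence Superrigidity for Ample Subgroups of Mapping Class Groups}
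\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a subgroup of the mapping class group of a closed surface of genus at least $5$, and suppose that every four-holed sphere supports a non-abelian free subgroup of $\G$. We prove that $\G$ is superrigid for measure equivalence and that all its free, ergodic, probability measure preserving actions are stably $OE$-superrigid. No normality is assumed, so this applies to every subgroup containing a term of the Johnson filtration. For a normal subgroup, one element supported non-peripherally on less than half of the surface is enough, and the bound of one half is optimal.

We also treat punctured surfaces, classify the groups in question up to measure equivalence, and obtain $W^*$-superrigidity for all free, ergodic, probability measure preserving actions of a large family of subgroups of surface braid groups.
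\end{abstract}

\maketitle

\section{Introduction}

Two free, ergodic, probability measure preserving (p.m.p.) actions of countable groups are \emph{stably orbit equivalent} if their orbit relations become isomorphic on sets of positive measure. Such an action is \emph{stably $OE$-superrigid} if every action stably orbit equivalent to it is stably conjugate to it, that is, conjugate to it up to induction from finite index subgroups and division by finite normal subgroups \cite[Definition 6.3]{CK15}. Groups admitting stably orbit equivalent actions are \emph{measure equivalent}. A group is \emph{$ME$-superrigid} if every countable group measure equivalent to it is virtually isomorphic to it.

The first superrigid actions were found by Furman \cite{Fu99a,Fu99b}. Kida \cite{Ki10,Ki08b} then proved that the mapping class group $\Mod(S)$ of a non-exceptional surface is $ME$-superrigid and that all its free, ergodic, p.m.p.\ actions are stably $OE$-superrigid. Chifan and Kida \cite{CK15} obtained the same for three families of normal subgroups: surface braid groups, Torelli groups and Johnson kernels. Some hypothesis on the subgroup is needed, since $\Mod(S)$ has free normal subgroups \cite{DGO17}. This raises the question of which subgroups of $\Mod(S)$ inherit its rigidity.

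The groups in \cite{CK15} are generated by multitwists. The proofs there recognize these multitwists and then apply a rigidity theorem for a simplicial complex built for the group at hand. We give two criteria that require neither multitwists nor any knowledge of generators. The first does not require normality either. We write $S_{g,n}$ for the orientable surface of genus $g$ with $n$ punctures, and $\Mod^*(S)$ for the extended mapping class group.

\begin{main}\label{A}
Let $S=S_{g,n}$ with either $n=0$ and $g\geq 5$, or $2g+n\geq 12$. Let $\G$ be any subgroup of $\Mod^*(S)$ such that every essential four-holed sphere in $S$ supports a non-abelian free subgroup of $\G$. Then $\G$ is $ME$-superrigid, and every free, ergodic, p.m.p.\ action of $\G$ is stably $OE$-superrigid.
\end{main}

The hypothesis passes to larger groups. For closed surfaces it holds for every term of the derived series of the Torelli group. Thus Theorem \ref{A} covers every subgroup that contains a term of the Johnson filtration, for instance the preimage of an arbitrary subgroup of $\mathrm{Sp}_{2g}(\mathbb Z)$.

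For normal subgroups a single element suffices. Call $Y\subset S$ a \emph{side} if $Y$ and its complement $Y^c$ are the two pieces of a splitting of $S$ into connected subsurfaces. A side is \emph{small} if it has smaller genus than $Y^c$ (when $g>0$) and fewer punctures than $Y^c$ (when $n>0$). In a closed surface this simply means $|\chi(Y)|<|\chi(S)|/2$.

\begin{main}\label{B}
Let $N$ be a normal subgroup of $\Mod(S)$. Suppose that some element of $N$ preserves a small side $Y$ and induces a mapping class of infinite order on the interior of $Y$. Then $N$ is $ME$-superrigid, and every free, ergodic, p.m.p.\ action of $N$ is stably $OE$-superrigid.

If $S$ is closed, then the conclusion fails in general for every side that is neither small nor a pair of pants.
\end{main}

For closed surfaces, Theorem \ref{B} applies to all terms of the Johnson filtration when $g\geq 4$. When $g\geq 3$ it applies to every normal subgroup containing a non-trivial power of a non-separating Dehn twist. The optimality comes from the examples of Clay, Mangahas and Margalit \cite{CMM21}. We do not claim optimality in the presence of punctures. Some cases of \cite{CK15}, such as braid groups on two strands and a few surfaces of low complexity, lie outside our theorems.

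The proof also decides when two of these groups are measure equivalent.

\begin{main}\label{C}
Suppose that $\G<\Mod^*(S)$ and $\La<\Mod^*(S')$ are both as in Theorem \ref{A}, or both as in Theorem \ref{B}. Then they are measure equivalent if and only if some homeomorphism $S\to S'$ carries $\G$ to a subgroup commensurable with $\La$.
\end{main}

For example, when $g\geq 5$, the preimages of two subgroups of $\mathrm{Sp}_{2g}(\mathbb Z)$ are measure equivalent exactly when these subgroups are commensurable after conjugation by a symplectic or antisymplectic integer matrix.

An action is \emph{stably $W^*$-superrigid} if its crossed product von Neumann algebra determines it up to stable conjugacy. Combining our results with the uniqueness theorem for Cartan subalgebras of Chifan, Ioana and Kida \cite{CIK15} gives the following.

\begin{mcor}\label{D}
Let $P$ be the pure braid group on $n$ strands of a closed orientable surface of genus $g$, where $g\geq 3$ and $n\geq 3$, or $g=2$ and $n\geq 5$. Alternatively, let $P=\PMod(S_{0,n})$ with $n\geq 7$. Let $\G$ be any subgroup of $P$ containing a term of the derived series of $P$. Then every free, ergodic, p.m.p.\ action of $\G$ is stably $W^*$-superrigid.
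\end{mcor}

Our hypotheses are modelled on those of the corresponding algebraic problem, the computation of abstract commensurators. Brendle and Margalit \cite{BM19} solved it for normal subgroups with an element supported in less than a third of the genus, and conjectured that a half is the right bound. McLeay \cite{Mc19} treated punctured surfaces, and Bowditch \cite{Bo16} proved a related combinatorial result for spheres. A condition close to that of Theorem \ref{A} appears, for normal subgroups of the Torelli group, in work announced by Bridson, Pettet and Souto (see the introduction of \cite{BM19}). An isomorphism between finite index subgroups is a special kind of measure equivalence, so Theorem \ref{taut} below also shows that such isomorphisms between our groups are conjugations. For other developments of Kida's method, see \cite{GH21,Gu26}.

\subsection{Comments on the proofs}
Theorems \ref{A} and \ref{B} are proved together, for a class of subgroups that we call \emph{ample}. As in \cite{Ki10,CK15}, the goal is to show that an isomorphism between the groupoids of two actions comes from mapping classes.

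We first show that such an isomorphism induces, at almost every point, a map $\varphi$ on the sides of medium size. These are analogues of the dividing sets of \cite{BM19}. We recognize their stabilizers by the presence of two commuting non-amenable normal subgroups, using Kida's reduction theory for subgroupoids.

The next step replaces the rigidity theorems for individual complexes. Twist a side many times about a curve $c$. Its images under $\varphi$ must acquire a large projection to some subsurface $W$. We propagate this projection along a graph of sides crossing $c$, and conclude that the images of the sides in a large family missing $c$ all miss $W$. The argument is inspired by Masur and Minsky's proof of the finiteness of tight geodesics \cite{MM00}, and connectedness of the graph is checked in the manner of Putman \cite{Pu08}.

It follows that $\varphi$ induces a quasi-isometry of curve complexes. A theorem of Rafi and Schleimer \cite{RS11} then supplies the mapping class.

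\subsection{Organization of the paper}
Section \ref{sec-pre} contains the surface topology and introduces ample subgroups. Section \ref{sec-gpd} recalls the reduction theory of subgroupoids and applies it to commuting subgroups. The main technical result is proved in Section \ref{sec-taut}. Theorems \ref{A}--\ref{C} are deduced in Section \ref{sec-me}, and Corollary \ref{D} in Section \ref{sec-w}.

\section{Preliminaries on mapping class groups}\label{sec-pre}

\subsection{Surfaces and sides}
We give $S=S_{g,n}$ a complete hyperbolic metric of finite area. Curves are essential simple closed curves, represented by geodesics, and multicurves are non-empty. Two multicurves \emph{cross} if their intersection number is positive, and \emph{miss} each other otherwise. A curve is \emph{basic} if it is non-separating or bounds a twice-punctured disc. Every pants decomposition contains a basic curve, so every multicurve misses one.

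A \emph{subsurface} is either $S$ or a component of the complement of a multicurve. A curve \emph{in} a subsurface $R$ is understood to be non-peripheral. We put $|R|=|\chi(R)|$. If $|R|=1$, then $R$ is a pair of pants or a one-holed torus, called a \emph{handle}.

Suppose that a multicurve $\sigma$ has exactly two complementary components, and that each curve of $\sigma$ borders both. We call these components \emph{sides}, and denote them by $Y$ and $Y^c$. No proper subset of $\partial Y=\sigma$ separates $S$. Any two components $R,R'$ of the complement of a multicurve $\tau$ are separated by a side with boundary in $\tau$: take the component of $S\setminus R$ containing $R'$.

The \emph{type} of a side $Y$ is $(a,a^*,m)$, where $a$ and $a^*$ are the genera of $Y$ and $Y^c$, and $m$ is the number of punctures in $Y$. Then $\partial Y$ has $g+1-a-a^*$ components, and
\[|Y|=g-1+a-a^*+m.\]
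The \emph{translates} of $Y$, meaning its images under $\Mod(S)$, are exactly the sides of the same type.

Suppose $|Y^c|\geq 2$. Let $e$ be an arc in $Y^c$ that is either non-separating with both ends on $\partial Y$, or joins $\partial Y$ to a puncture. A regular neighborhood of $Y\cup e$ is again a side, denoted by $Y+e$, and it is the union of $Y$ and a pair of pants. Its type is
\begin{itemize}
\item $(a+1,a^*,m)$ if $e$ joins two different components of $\partial Y$;
\item $(a,a^*-1,m)$ if $e$ joins a component of $\partial Y$ to itself;
\item $(a,a^*,m+1)$ if $e$ ends at a puncture.
\end{itemize}
For such an arc $e$ in $Y$, we put $Y-e=(Y^c+e)^c$.

\begin{lem}\label{meet}
Let $X\subset Z$ be sides, with $X$ not a pair of pants, and let $P=X+e$. If $P\not\subset Z$, then $\Stab(P)\cap\Stab(Z)<\Stab(X)$ in $\Mod(S)$.
\end{lem}

\begin{proof}
Let $C$ be the component of the intersection of the interiors of $P$ and $Z$ that contains $X$. It is locally convex, so it is $\pi_1$-injective, and Gauss--Bonnet gives
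\[2\pi|\chi(C)|\leq \mathrm{area}(C)<\mathrm{area}(P)=2\pi(|X|+1).\]
Hence $\chi(C)=\chi(X)$. As no two components of $\partial X$ are isotopic, $C$ is isotopic to $X$. The other components of the intersection lie in the pair of pants $P\setminus X$. If $h$ preserves $P$ and $Z$, then $hX$ lies in one of the components, and it cannot lie in a pair of pants. So $hX\subset C$, and $hX=X$.
\end{proof}

\subsection{Mapping class groups}
For a subsurface $R$, the groups $\Mod(R)$ and $\PMod(R)$ are those of its interior, so that boundary twists are trivial in them. An element preserving $R$ \emph{acts trivially} on $R$ if its image in $\Mod(R)$ is trivial. A subgroup of $\Mod(R)$ is \emph{non-elementary} if it contains two independent pseudo-Anosov elements. Non-amenable irreducible subgroups are non-elementary, and so are infinite normal subgroups of non-elementary groups.

Let $\Mod(S;3)$ be the kernel of the action on $H_1(S;\mathbb Z/3)$. If an element of this torsion-free group preserves a multicurve $\sigma$, then it preserves each curve of $\sigma$, each complementary component $R$, and each end of $R$. Its image in $\PMod(R)$ is trivial or of infinite order. If it acts trivially on every component, it is a multitwist along $\sigma$. For all this, see \cite{Iv92} or \cite[Section 2]{CK15}.

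Let $t_v$ be the Dehn twist about $v$. Let $G(R)<\Mod(S)$ be the group generated by the twists about curves in $R$ and components of $\partial R$. It is the group of classes that are supported in $R$ and fix every puncture. We use two classical facts on generators \cite[Chapters 4, 5 and 9]{FM12}.

\begin{enumerate}
\item[(D1)] If two curves $u,v$ in $R$ meet once, then $G(R)$ is generated by $t_v$ and $G(R\setminus u)$.
\item[(D2)] Suppose $R$ is planar. Draw it as a disc whose other boundary components and punctures, called \emph{holes}, lie on a horizontal line. For a set $I$ of holes, let $v_I$ be the curve surrounding the holes of $I$ and passing above the other holes. Then $G(R)$ is generated by the boundary twists and the twists about the curves $v_{ij}$. For $i<j<k$, the lantern relation expresses the twist about $v_{ik}$ in terms of boundary twists and the twists about $v_{ij}$, $v_{jk}$ and $v_{ijk}$.
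\end{enumerate}

Fact (D1) is the inductive step in the proof of the Dehn--Lickorish theorem. It follows from the connectedness of the graph of non-separating curves in which edges record a single intersection.

\subsection{Complexes of curves}
Let $\cc(S)$ be the complex of curves. We use the subsurface projections of \cite{MM00}. Here $W$ ranges over the essential annuli and the subsurfaces other than pairs of pants, and the only curve in an annulus is its core. A multicurve \emph{cuts} $W$ if it crosses some curve in $W$.

Fix a finite set $\mu$ of curves filling $S$. For a multicurve $D$ cutting $W$, let $d_W(D)$ be the diameter of the projection of $\mu\cup D$ to $\cc(W)$. We need three properties.

\begin{enumerate}
\item[(P1)] There is a constant $\kappa$ such that $|d_W(D)-d_W(D')|\leq\kappa$ whenever $D$ and $D'$ miss each other and both cut $W$.
\item[(P2)] For each $D$, the numbers $d_W(D)$ are bounded independently of $W$.
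\item[(P3)] For each $M$, only finitely many $D$ satisfy $d_W(D)\leq M$ for all $W$ cut by $D$.
\end{enumerate}

The first is \cite[Lemma 2.3]{MM00}. The other two follow from the Choi--Rafi formula \cite{CR07}, in its version for curves \cite{Wa14}, which compares the logarithm of the intersection number with the sum of the large projections.

The next statement combines \cite[Corollary 1.1 and Theorem 1.2]{RS11} with the Ivanov--Korkmaz--Luo theorem, as explained there.

\begin{theorem}[Rafi--Schleimer]\label{RS}
Let $S$ and $S'$ be surfaces, each with $3g-3+n\geq 4$. If $\cc(S)$ and $\cc(S')$ are quasi-isometric, then $S$ and $S'$ are homeomorphic. Every quasi-isometry of $\cc(S)$ is at bounded distance from a unique element of $\Mod^*(S)$.
\end{theorem}

\subsection{Ample subgroups}
Let $\G<\Mod^*(S)$. For a union $U$ of disjoint subsurfaces, let $\G_U$ be the group of elements of $\G$ supported in $U$. The stabilizer in $\G$ of a multicurve $\sigma$ or a subsurface $R$ is denoted by $\G(\sigma)$ or $\G(R)$.

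We say that $\G$ \emph{moves} $R$ if $\G(R)$ has infinite image in $\Mod^*(R)$. We say that $\G$ \emph{fills} $R$ if $\G_R$ has non-elementary image in $\Mod(R)$. Neither property changes on passing to a finite index subgroup. A group that fills $R$ moves every subsurface containing $R$.

\begin{definition}\label{ample}
A subgroup $\G<\Mod^*(S)$ is \emph{ample} if one of the following holds.
\begin{enumerate}
\item[(I)] It fills every subsurface that it moves, and it fills all translates of some small side $Y_0$.
\item[(II)] It fills every subsurface that it moves, except possibly handles, and it fills all translates of some side $Y_0$ that is properly contained in a small side.
\end{enumerate}
\end{definition}

\begin{lem}\label{examples}
The following assertions hold.
\begin{enumerate}
\item[(i)] Let $N\vartriangleleft\Mod(S)$ move a small side. Then every subgroup of $N$ containing a term of the derived series of $N$ is ample of type {\rm (I)}.
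\item[(ii)] The groups in Theorem \ref{A} are ample of type {\rm (II)}.
\item[(iii)] In a closed surface, every four-holed sphere supports a non-abelian free subgroup of each term of the derived series of the Torelli group.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We use a commutator trick, as in \cite{BM19,CK15}. Suppose that $N$ moves $R$. Some $f\in N\cap\Mod(S;3)$ preserves $R$ and satisfies $fu\neq u$ for a curve $u$ in $R$. Then $[f,t_u]=t_{fu}t_u^{-1}$ lies in $N_R\cap\Mod(S;3)$ and acts non-trivially on $R$. So the image of $N_R\cap\Mod(S;3)$ is an infinite normal subgroup of $\PMod(R)$, and $N$ fills $R$. The derived subgroups of a non-elementary group are non-elementary. Hence all the groups in question move and fill the same subsurfaces as $N$.

(ii) Let $|R|\geq 2$. Every curve in $R$ lies in some four-holed sphere contained in $R$, and $\G$ fills that sphere. So the image of $\G_R$ in $\Mod(R)$ is irreducible and non-amenable, and $\G$ fills $R$.

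It remains to find a small side $Y_1$ with $|Y_1|\geq 3$, since we can then take $Y_0=Y_1-e$. Put $m=\max\{0,\lfloor (n-1)/2\rfloor\}$. Take $Y_1$ of type $(0,1,m)$ if $g\geq 1$, and of type $(0,0,m)$ if $g=0$. Then $|Y_1|$ equals $g-2+m$ or $m-1$, respectively, and is at least $3$.

(iii) Let $u,v$ be crossing curves in the four-holed sphere. The group $F=\langle t_u,t_v\rangle$ is free of rank two. The algebraic intersection number of $u$ and $v$ is zero, so $F$ acts on homology through an abelian group. Hence $[F,F]$ lies in the Torelli group, and its derived subgroups are as required.
\end{proof}

The quotient of the Torelli group by any term of the Johnson filtration is nilpotent. Thus (iii) justifies the examples in the introduction. For Theorem \ref{B}, note that a side of type $(0,g-3,0)$ is a four-holed sphere, and is small when $g\geq 4$.

Let $\G$ be ample. Put $Y_1=Y_0$ in type (I), and in type (II) fix a small side $Y_1\supsetneq Y_0$. A side $Y$ is \emph{middle} if each of $Y$ and $Y^c$ contains a translate of $Y_1$. The set of middle sides is invariant under $\Mod(S)$ and under taking complements. Let $(a,a^*,m)$ be the type of $Y_1$. Smallness gives $2a+1\leq g$ if $g\geq 1$, and $2m+1\leq n$ if $n\geq 1$.

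\begin{lem}\label{middle}
With this notation, the following assertions hold.
\begin{enumerate}
\item[(i)] The group $\G$ fills every middle side $Y$. In type {\rm (II)}, $Y$ contains infinitely many sides $X$ such that $\G$ fills both $X$ and $X^c$.
\item[(ii)] If $b,b^*\in\{a,a+1\}$, $b+b^*\leq g$ and $m\leq k\leq n-m$, then $(b,b^*,k)$ is the type of a middle side.
\item[(iii)] We have $3g-3+n\geq 4$, and every non-trivial element of $\Mod^*(S)$ has infinitely many conjugates under $\G$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A side containing a translate of $Y_0$ is moved by $\G$. Either it equals that translate or it is not a handle, so it is filled. In type (II), the group $G(Y_1)$ carries $Y_0$ to infinitely many sides inside $Y_1$. Their complements contain $Y_1^c$, hence a translate of $Y_0$. This gives the second claim.

(ii) Attach arcs to $Y_1$ so as to lower $a^*$ to $b^*$, then raise $a$ to $b$, and then raise $m$ to $k$. The type $(b^*,b,n-k)$ of the complement is reached in the same way.

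(iii) The side $Y_1$ is small and is not a pair of pants. If $g=0$, this forces $n\geq 7$. If $Y_1$ is a handle, it forces $g\geq 3$. In the remaining cases $|Y_1|\geq 2$ and $|Y_1^c|\geq |Y_1|+2$, so $2g-2+n\geq 6$. This proves the inequality.

Suppose that $h$ centralizes a finite index subgroup of $\G$. For each translate $Y$ of $Y_0$, it commutes with an element that is supported in $Y$ and pseudo-Anosov there, so $hY=Y$. Thus $h$ moves the points of $\cc(S)$ a bounded distance. By Theorem \ref{RS}, $h$ is trivial.
\end{proof}

\section{Groupoids from mapping class groups}\label{sec-gpd}

In this section $\G<\Mod(S;3)$ and $\La<\Mod(S';3)$ are arbitrary infinite subgroups, and both surfaces satisfy $3g-3+n\geq 2$. Suppose that the groupoids of a p.m.p.\ action of $\G$ and of a p.m.p.\ action of $\La$ have isomorphic restrictions to non-negligible sets. We identify the two restrictions with one groupoid $\cg$ on a space $A$, with source and range maps $s$ and $r$. It carries homomorphisms
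\[\rho\colon\cg\to\G,\qquad \rho'\colon\cg\to\La,\]
both with trivial kernel. For $H<\G$ we put $[H]=\rho^{-1}(H)$, and for $H<\La$ we put $[H]'=(\rho')^{-1}(H)$. The setting is symmetric in $\G$ and $\La$.

A statement holds \emph{locally} if every non-negligible set has a non-negligible subset on which it holds. Equivalently, it holds on each piece of a countable partition of $A$. In proofs of local statements we shrink $A$ finitely many times without changing notation.

\subsection{Preliminary results on subgroupoids}
The groupoid $[H]$ is nowhere finite if $H$ is infinite. It is amenable if $H$ is amenable, and nowhere amenable otherwise. Poincar\'e recurrence gives the following.
\begin{enumerate}
\item[(G0)] If $[H]\subset[H_1]$ on a non-negligible set, then every element of $H$ has a non-zero power in $H_1$.
\end{enumerate}
If $\cs$ is a subgroupoid with $\rho(\cs)\subset L$ and $K\vartriangleleft L$, then $\cs\cap[K]$ is normal in $\cs$. Indeed, $\cs$ is covered by countably many bisections on which $\rho$ is constant, and conjugation by each of them preserves $\cs\cap[K]$.

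We recall Kida's reduction theory \cite{Ki08a,Ki10} in the form given in \cite[Section 3.2]{CK15}. We state it for $\rho$, and it applies equally to $\rho'$.

Let $\cs$ be a nowhere finite subgroupoid. It is \emph{reducible} if locally $\rho(\cs)$ preserves a multicurve. In that case it has, locally, a \emph{canonical reduction system} (CRS). This is a multicurve $\sigma$ preserved by $\rho(\cs)$, such that no curve crossing $\sigma$ is invariant on a non-negligible set. We call the components $R$ of $S\setminus\sigma$ the \emph{components of $\cs$}. Let $\partial_2\cc(R)$ be the space of subsets of $\partial\cc(R)$ with one or two elements. Locally, each component is of exactly one of three kinds.
\begin{itemize}
\item[T:] $\rho(\cs)$ acts trivially on $R$.
\item[IA:] No curve in $R$ is invariant on a non-negligible set, but there is an $\cs$-equivariant measurable map $A\to\partial_2\cc(R)$.
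\item[IN:] On no non-negligible set is there an invariant curve in $R$ or an equivariant map to $\partial_2\cc(R)$.
\end{itemize}
We always shrink $A$ so that these data are constant. In the following statements, $\cn\vartriangleleft\cs$ are nowhere finite subgroupoids.

\begin{enumerate}
\item[(G1)] If $\cn$ is amenable and $\cs$ is nowhere amenable, then $\cs$ is reducible. If $\cn$ is reducible, then so is $\cs$, and the CRS of $\cn$ is contained in that of $\cs$ \cite[Lemma 3.5]{CK15}.
\item[(G2)] A reducible subgroupoid has no IN component if it is amenable, and has one if it is nowhere amenable \cite[Lemmas 3.9 and 3.10]{CK15}.
\item[(G3)] For an infinite reducible $H<\G$, the CRS of $[H]$ is that of $H$. A component is T, IA or IN according as the image of $H$ on it is trivial, infinite and virtually cyclic, or non-elementary \cite[Lemma 3.11]{CK15}.
\item[(G4)] Suppose that $\cs$ is reducible. Each IA or IN component of $\cn$ is a component of $\cs$ of the same kind, and $\cn$ acts trivially on the other components of $\cs$.
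\item[(G5)] Call an action \emph{universally amenable} if it is amenable for every quasi-invariant measure. The action of $\Mod(R)$ on $\partial_2\cc(R)$ is universally amenable. Suppose that $\cs$ has a homomorphism with trivial kernel to a countable group $L$, and an equivariant map to a universally amenable $L$-space. Then $\cs$ is amenable.
\end{enumerate}

For IA components, (G4) is \cite[Theorem 3.8]{CK15}. An IN component of $\cn$ contains no curve of the CRS of $\cs$, so by (G1) it is a component of $\cs$, and it is IN by definition. The remaining components of $\cs$ lie in T components of $\cn$. For (G5), see \cite[Chapters 3 and 4]{Ki08a} and \cite[Section 3]{GH21}. Universal amenability passes to products, to subgroups, and to extensions by an amenable group acting trivially.

\subsection{Commuting subgroups}
The next lemma transfers a product structure from $\G$ to $\La$.

\begin{lem}\label{commuting}
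Let $L<\G$ be reducible, with commuting non-amenable normal subgroups $M_1$ and $M_2$. Then $[L]$ is reducible for $\rho'$. Locally, let $\sigma$ be its CRS for $\rho'$. Let $U_1$ be the union of the IN components of $[M_1]$. Let $U_2$ be the union of the components of $S'\setminus\sigma$ outside $U_1$ on which $[M_2]$ acts non-trivially. Then the following hold.
\begin{enumerate}
\item[(i)] For every $b\in M_2$, the groupoid $[\langle b\rangle]$ locally acts trivially on the components of $U_1$.
\item[(ii)] The groups $\La_{U_1}$ and $\La_{U_2}$ are commuting non-amenable normal subgroups of $\La(\sigma)$. In particular, $U_1$ and $U_2$ are non-empty.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b\in M_2$ be non-trivial. Both $[\langle b\rangle]$ and $[M_1]$ are normal in $[\langle b\rangle M_1]$. By (G1), the last groupoid is reducible for $\rho'$. Hence so is $[M_1]$, and then so is $[L]$. By (G4), the components of $U_1$ are IN components of both $[L]$ and $[\langle b\rangle M_1]$. By (G2), they are not IN for $[\langle b\rangle]$. So (G4) gives (i).

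For $i=1,2$, let $K_i\vartriangleleft\La(\sigma)$ consist of the elements acting trivially on all components outside $U_i$. Each such element is the product of a multitwist along $\sigma$ and a mapping class supported in $U_i$. So the commutator subgroup of $K_i$ lies in $\La_{U_i}$. The groups $\La_{U_i}$ commute and are normal in $\La(\sigma)$. It remains to show that $K_1$ and $K_2$ are non-amenable.

The group $M_2$ is reducible and non-amenable, so it has an IN component $R\subset S$. By (G3) and (G4), $R$ is also an IN component of $[L]$ for $\rho$. Choose $b\in M_2$ that is pseudo-Anosov on $R$. By (i) and the definition of $U_2$, the normal subgroupoid $\ck=[L]\cap[K_2]'$ of $[L]$ contains $[\langle b\rangle]$ after shrinking. By (G0), $\rho(\ck)$ does not act trivially on $R$. So $R$ is IN for $\ck$ by (G4), and $\ck$ is not amenable by (G2). Hence $K_2$ is non-amenable.

Finally, each component of $S'\setminus\sigma$ outside $U_1$ is either an IA component of $[M_1]$ or one on which $[M_1]$ acts trivially. Let $R_1,\dots,R_p$ be the components of the first kind. Let $L_0<\La(\sigma)$ consist of the elements acting trivially on those of the second kind. Then $\rho'([M_1])\subset L_0$, and $[M_1]$ has an equivariant map to $\Delta=\prod_j\partial_2\cc(R_j)$. The kernel of $L_0\to\prod_j\PMod(R_j)$ is $K_1$. If $K_1$ were amenable, then $L_0$ would act on $\Delta$ universally amenably, and $[M_1]$ would be amenable by (G5). This is false, so $K_1$ is non-amenable.
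\end{proof}

\section{Tautness of ample subgroups}\label{sec-taut}

A \emph{$(\G,\La)$-coupling} is a non-zero $\sigma$-finite standard measure space $\Sigma$ with a measure preserving action of $\G\times\La$, such that each factor has a fundamental domain of finite measure. Two groups are measure equivalent exactly when they have a coupling \cite{Fu99b}. If $\G$ and $\La$ lie in a countable group $G$, a map $F\colon\Sigma\to G$ is \emph{equivariant} if $F((\gamma,\lambda)z)=\gamma F(z)\lambda^{-1}$ almost everywhere.

Following \cite{BFS13,Ki11}, $\G$ is \emph{taut} relative to $G$ if every $(\G,\G)$-coupling has an equivariant measurable map to $G$, and every non-trivial element of $G$ has infinitely many conjugates under $\G$.

\begin{theorem}\label{taut}
Let $\G<\Mod^*(S)$ and $\La<\Mod^*(S')$ be ample of the same type, and let $\Sigma$ be a $(\G,\La)$-coupling. Then $S$ and $S'$ are homeomorphic. After identifying them, there is a unique equivariant measurable map $\Sigma\to\Mod^*(S)$. In particular, every ample subgroup is taut relative to $\Mod^*(S)$.
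\end{theorem}

Until the last step of the proof, we assume that $\G<\Mod(S;3)$ and $\La<\Mod(S';3)$ are ample of the same type, and that $\cg,\rho,\rho'$ are as in Section \ref{sec-gpd}.

\subsection{Geometric subgroupoids}
Note that $\G(Y)=\G(\partial Y)$ for a side $Y$, and that $\G_Y$ is the kernel of the action of $\G(Y)$ on $Y^c$. If $\G$ fills $Y$ and $Y^c$, then $\G_Y$ and $\G_{Y^c}$ are commuting non-amenable normal subgroups of $\G(Y)$. In this case $\G(Y)$ has CRS $\partial Y$, and both sides are IN.

\begin{lem}\label{maximal}
Suppose that $\G$ fills the sides $Y$ and $Y^c$. Let $\tau$ be a multicurve in $S'$ with $[\G(Y)]\subset[\La(\tau)]'$. Suppose that $\La(\tau)$ has commuting non-amenable normal subgroups $M_1$ and $M_2$. Then locally $[\G(Y)]=[\La(\tau)]'$, and, after possibly exchanging $Y$ and $Y^c$,
\[[M_1]'\subset[\G_Y],\qquad [M_2]'\subset[\G_{Y^c}].\]
Moreover, $Y$ is then the only IN component of $[M_1]'$ for $\rho$.
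\end{lem}

\begin{proof}
Apply Lemma \ref{commuting} to $\La(\tau)$, with the roles of $\G$ and $\La$ exchanged. The CRS of $[\La(\tau)]'$ for $\rho$ has at least two complementary components. It is invariant under $[\G(Y)]$, so it is contained in $\partial Y$. As it separates $S$, it equals $\partial Y$. This gives $[\La(\tau)]'\subset[\G(Y)]$, and hence equality.

The sets $U_1$ and $U_2$ of Lemma \ref{commuting} are non-empty and disjoint, so we may assume $U_1=Y$ and $U_2=Y^c$. Thus $Y$ is the only IN component of $[M_1]'$. By (G4), $Y^c$ is IN for $[M_2]'$. By symmetry between $M_1$ and $M_2$, it is the only IN component of $[M_2]'$. By (G4) again, each of the two groupoids acts trivially on the other side.
\end{proof}

\begin{prop}\label{sides}
Let $Y$ be a middle side of $S$. Then locally there is a side $Y'$ of $S'$ such that $\La$ fills $Y'$ and $(Y')^c$, and
\[[\G(Y)]=[\La(Y')]',\qquad [\G_Y]=[\La_{Y'}]',\qquad [\G_{Y^c}]=[\La_{(Y')^c}]'.\]
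\end{prop}

\begin{proof}
Put $\cl=[\G(Y)]$. Apply Lemma \ref{commuting} to $\G(Y)$, with $M_1=\G_Y$ and $M_2=\G_{Y^c}$, to obtain $\sigma$, $U_1$ and $U_2$. By Lemma \ref{maximal}, $\cl=[\La(\sigma)]'$.

\medskip\noindent\emph{Case 1: $\La$ fills two components of $S'\setminus\sigma$.}
Let $Y'$ be a side separating them, with $\partial Y'\subset\sigma$. Each of $Y'$ and $(Y')^c$ is moved by $\La$. If one of them is a handle, it is one of the two filled components. So $\La$ fills both.

Apply Lemma \ref{maximal} with $\tau=\partial Y'$. After possibly replacing $Y'$ by its complement, we get $\cl=[\La(Y')]'$, $[\La_{Y'}]'\subset[\G_Y]$ and $[\La_{(Y')^c}]'\subset[\G_{Y^c}]$. Now apply the same lemma with the roles of the two groups exchanged. It places $[\G_Y]$ and $[\G_{Y^c}]$ inside $[\La_{Y'}]'$ and $[\La_{(Y')^c}]'$, in some order. The intersection of the last two groupoids is amenable, since $\La_{Y'}\cap\La_{(Y')^c}$ consists of multitwists. This forces the order to be the stated one, and the inclusions are equalities.

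\medskip\noindent\emph{Case 2: $\La$ fills at most one component of $S'\setminus\sigma$.}
We show that this cannot happen. The groups $\La_{U_1}$ and $\La_{U_2}$ are non-amenable, so $\La$ moves at least two components. In type (I) this is already a contradiction. Assume then that both groups are of type (II).

We claim that, after possibly replacing $Y$ by $Y^c$, the groupoid $[\G_Y]$ acts trivially on every component of $S'\setminus\sigma$ that is not a handle. A component that is neither filled nor a handle is not moved by $\La$. So we need only consider a filled component $R$, if there is one.

Let $K$ be the kernel of the action of $\La(\sigma)$ on $R$. It commutes with $\La_R$, and it contains $\La_{U_1}$ or $\La_{U_2}$. By Lemma \ref{maximal}, we may name the sides so that $[K]'\subset[\G_Y]$. The component $R$ is IN for $\cl$ by (G3). If $[\G_Y]$ acted non-trivially on $R$, then $R$ would be IN for $[\G_Y]$ by (G4). Choose $b\in\G_{Y^c}$ that is pseudo-Anosov on $Y^c$. Lemma \ref{commuting}(i) would give $[\langle b\rangle]\subset[K]'\subset[\G_Y]$ locally, contradicting (G0). This proves the claim.

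Now let $X\subset Y$ be a side such that $\G$ fills $X$ and $X^c$. Let $U(X)$ be the union of the IN components of $[\G_X]$ for $\rho'$. Since $[\G_X]\subset[\G_Y]$, the curves of $\sigma$ and the curves in non-handle components of $S'\setminus\sigma$ are invariant under $[\G_X]$. Each component of $U(X)$ therefore lies in a handle of $S'\setminus\sigma$, and so equals that handle. Thus there are only finitely many possibilities for $U(X)$.

On the other hand, apply Lemmas \ref{commuting} and \ref{maximal} to $X$. They show that $[\La_{U(X)}]'$ has exactly one IN component for $\rho$, which is $X$ or $X^c$. Hence $U(X)$ determines $X$ among the sides contained in $Y$. By Lemma \ref{middle}(i), there are infinitely many choices for $X$. Taking a large finite number of them and shrinking $A$, we reach a contradiction.
\end{proof}

The side $Y'$ is unique, being the only IN component of $[\G_Y]$ for $\rho'$. We denote it by $\varphi_x(Y)$ on the piece containing $x$. For almost every $x\in A$, this defines a map $\varphi_x$ from the middle sides of $S$ to the sides of $S'$. It depends measurably on $x$ and commutes with taking complements. Conjugating the equalities of Proposition \ref{sides} by a bisection on which $\rho$ and $\rho'$ are constant, we obtain
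\begin{equation}\label{equiv}
\varphi_{r(\mathsf g)}(\rho(\mathsf g)Y)=\rho'(\mathsf g)\,\varphi_{s(\mathsf g)}(Y)\qquad\text{for almost every }\mathsf g\in\cg.
\end{equation}

\begin{lem}\label{phi}
For almost every $x$, the map $\varphi=\varphi_x$ has the following properties.
\begin{enumerate}
\item[(i)] It is injective and preserves inclusions.
\item[(ii)] Let $X,P,Z$ be middle sides, where $P$ and $Z$ both contain $X$ or are both contained in $X$. Suppose that $\Stab(P)\cap\Stab(Z)<\Stab(X)$. Then every curve missing $\partial\varphi(P)$ and $\partial\varphi(Z)$ misses $\partial\varphi(X)$.
\end{enumerate}
\end{lem}

\begin{proof}
There are countably many conditions, each involving finitely many sides. So we may assume that $\varphi$ is constant on the sides involved, and that the equalities of Proposition \ref{sides} hold for them.

If $Y\subset Z$, then $[\La_{\varphi(Y)}]'\subset[\La_{\varphi(Z)}]'$. By (G0), some element that is pseudo-Anosov on $\varphi(Y)$ is supported in $\varphi(Z)$. So $\varphi(Y)\subset\varphi(Z)$. The converse is proved in the same way, and (i) follows.

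In (ii), passing to complements, we may assume $X\subset P\cap Z$. Suppose that a curve $w$ misses $\partial\varphi(P)$ and $\partial\varphi(Z)$, but crosses $\partial\varphi(X)$. The subsurface $R$ spanned by $\varphi(X)$ and $w$ lies in $\varphi(P)\cap\varphi(Z)$. It properly contains the filled side $\varphi(X)$, so it is moved by $\La$ and is not a handle. Hence $\La$ fills $R$. We have
\[[\La_R]'\subset[\La(\varphi(P))]'\cap[\La(\varphi(Z))]'=[\G(P)]\cap[\G(Z)]\subset[\G(X)]=[\La(\varphi(X))]'.\]
By (G0), some element that is pseudo-Anosov on $R$ preserves $\partial\varphi(X)$. This is impossible, since the component of $\partial\varphi(X)$ crossed by $w$ is a curve in $R$.
\end{proof}

\subsection{Twisting about a basic curve}\label{subsec-twist}
Fix a basic curve $c$ in $S$ and put $t=t_c$. Let $G_c$ be the group generated by the twists about curves missing $c$. It contains $\G(c)$, and $t$ is central in it.

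\begin{definition}
Two middle sides $X\subset Z$ are \emph{linked} if there are middle sides $P\supset X$ and $Q\subset Z$, whose boundaries miss $c$, such that
\[\Stab(P)\cap\Stab(Z)<\Stab(X),\qquad \Stab(Q)\cap\Stab(X)<\Stab(Z).\]
We call $P$ and $Q$ \emph{witnesses}. Let $\sim$ be the equivalence relation generated by being linked.
\end{definition}

The relation is invariant under $G_c$ and under taking complements. The translate of a linked pair by a power of $t$ has the same witnesses. By Lemma \ref{meet} and its version for complements, the two inclusions of stabilizers hold whenever
\begin{equation}\label{criterion}
P=X+e,\qquad Q=Z-e',\qquad P\not\subset Z,\qquad X\not\subset Q.
\end{equation}

\begin{lem}\label{links}
There are middle sides $Y\subset P$ such that $\partial Y$ crosses $c$, $\partial P$ misses $c$, and $G_c=K\langle t\rangle$, where
\[K=\{\,h\in G_c\mid hY\sim Y\,\}.\]
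\end{lem}

\begin{proof}
The set $K$ is a subgroup. It contains $t_v$ whenever $v$ misses both $c$ and $\partial Y$. It also contains $t_v$ whenever $v$ misses both $c$ and $\partial Z$, for some $Z$ linked with $Y$, since then $t_vY\sim t_vZ=Z\sim Y$. We show that these twists, together with $t$, generate $G_c$. All the sides used below are middle by Lemma \ref{middle}(ii), whose notation we keep.

\medskip\noindent\emph{Case 1: $c$ is non-separating.}
Take $Y$ of type $(a,a,m)$. Its boundary components are $y_0,\dots,y_b$, where $b=g-2a\geq 1$. Place $Y$ so that $c$ meets $y_0$ and $y_1$ once each, and misses the other $y_j$. Put $\delta=c\cap Y$, $\gamma=c\cap Y^c$ and $P=Y+\gamma$. The side $P$ has type $(a+1,a,m)$ and contains $c$.

Call a curve $v$ \emph{good} if it satisfies three conditions:
\begin{itemize}
\item it is disjoint from $c$;
\item it meets $\partial Y$ in exactly two points, which lie on different components;
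\item $v\cap Y^c$ is not isotopic to $\gamma$, or $v\cap Y$ is not isotopic to $\delta$.
\end{itemize}
We claim that $t_v\in K$ for every good $v$. By symmetry between $Y$ and $Y^c$, we may assume that $e=v\cap Y^c$ is not isotopic to $\gamma$.

The side $Z=Y+e$ has type $(a+1,a,m)$ and contains $v$. The pair of pants $P\setminus Y$ contains only one isotopy class of arcs joining $y_0$ to $y_1$. So $Z\neq P$, and hence $P\not\subset Z$. The arc $\delta$ is non-separating in $Z$, and $Q=Z-\delta$ has type $(a,a,m)$ or $(a+1,a+1,m)$. It is disjoint from $c$, so it does not contain $Y$. By \eqref{criterion}, $Y$ and $Z$ are linked. This proves the claim.

Next, cut $S\setminus c$ along $y_2,\dots,y_b$ in turn. For each such $y_j$, there is a good curve meeting $y_0$ and $y_j$ once each and missing the other $y_i$. Then cut along $a$ disjoint curves in $Y\setminus\delta$ and $a$ disjoint curves in $Y^c\setminus\gamma$, so as to make both parts planar. Each of these curves has a dual curve in the same part that misses the others. By (D1), it remains to show $G(\Pi)<K\langle t\rangle$ for the resulting planar surface $\Pi$.

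The curve $c$ gives two boundary components $c^+$ and $c^-$ of $\Pi$. They are joined by the two arcs coming from $y_0$ and $y_1$. Draw $\Pi$ as a disc bounded by $c^-$, with all holes on a horizontal line, and with $y_0$ and $y_1$ running vertically up and down from $c^+$. The holes coming from $Y$ lie to the left of $c^+$, and those coming from $Y^c$ lie to its right. Their numbers are $|Y|$ and $|Y^c|$. Both are at least $2$, since $|Y|,|Y^c|>|Y_1|$.

Consider the generators in (D2). Each boundary twist is $t$ or fixes $Y$. A curve surrounding two holes on the same side of $c^+$ misses $\partial Y$. Now let $i$ be a left hole and $j$ a right hole. Each of the curves surrounding $\{i,c^+\}$, $\{c^+,j\}$ and $\{i,c^+,j\}$ meets $y_0$ and $y_1$ once each. On at least one side, it separates a single hole from the remaining holes of that side. Its arc on that side therefore does not bound a rectangle with $\delta$ or $\gamma$, so the curve is good. The lantern relation now takes care of $v_{ij}$. This finishes Case 1.

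\medskip\noindent\emph{Case 2: $c$ bounds a neighborhood of an arc $\alpha$ joining two punctures $p$ and $q$.}
Put $k=\lfloor n/2\rfloor$, so that $m\leq k$ and $k+1\leq n-m$. If $n$ is even, then also $m\leq k-1$. Take $Y$ of type $(a,a+1,k)$ if $g\geq 1$, and of type $(0,0,k)$ if $g=0$. Place it so that $q\in Y$, $p\in Y^c$, and $\alpha$ meets $\partial Y$ exactly once, on a component $y_0$. Put $P=Y+(\alpha\cap Y^c)$.

Let $e$ be an arc in $Y^c$, disjoint from $\alpha$, that is non-separating or ends at a puncture other than $p$. We claim that $Y$ is linked with a side $Z\supset Y+e$. If $n$ is even, or if $e$ ends at a puncture, put $Z=Y+e$. Otherwise $n\geq 3$ is odd, and $Y^c$ has a puncture other than $p$. We then form $Z$ by attaching to $Y+e$ one more arc, disjoint from $\alpha$ and ending at that puncture.

Both $Z$ and $Q=Z-(\alpha\cap Z)$ are middle, and $Q$ is disjoint from $\alpha$. We have $p\in P\setminus Z$ and $q\in Y\setminus Q$, so \eqref{criterion} holds. This proves the claim. Consequently $t_v\in K$ for every curve $v\subset Y+e$ missing $c$.

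Remove the disc bounded by $c$, and cut along the components $y_j\neq y_0$ of $\partial Y$. Each $y_j$ has a dual curve that meets $\partial Y$ only once in $y_0$ and once in $y_j$. This curve lies in some $Y+e$ as above. Then cut the two parts until they are planar, as in Case 1. By (D1), we are reduced to a disc with holes, bounded by $c$ and divided by a vertical chord coming from $y_0$.

In (D2), the only generators that do not preserve $Y$, apart from $t$, are the twists about the curves $v_{ij}$ with $i$ in $Y$ and $j$ in $Y^c$. Such a curve meets $Y^c$ in one arc, which surrounds the single hole $j$. If $j$ is a puncture or a component of $\partial Y$, then $v_{ij}\subset Y+e$ for an arc $e$ from $y_0$ to $j$. Otherwise $j$ comes from a non-separating curve of $Y^c$. In that case $e=v_{ij}\cap Y^c$ is non-separating, and again $v_{ij}\subset Y+e$. So all these twists lie in $K$.
\end{proof}

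\begin{prop}\label{nonfilling}
Let $P$ be as in Lemma \ref{links}. For almost every $x$, some curve of $S'$ misses $\partial\varphi_x(hP)$ for all $h\in G_c$.
\end{prop}

\begin{proof}
Put $\varphi=\varphi_x$, and write $D(X)=\partial\varphi(X)$. A family of curves that fills $S'$ has a finite subfamily that fills. Also $tP=P$ and $G_c=K\langle t\rangle$. So it suffices to treat finitely many elements $h_1,\dots,h_l\in K$.

Choose a finite set $E$ of middle sides that contains $Y,h_1Y,\dots,h_lY$ and is connected by links. Let $E_0$ consist of the sides $h_iP$ and of witnesses for these links. Every element of $E_0$ is fixed by $t$. By (P2), there is $M$ such that $d_W(D(V))\leq M$ whenever $V\in E_0$ and $D(V)$ cuts $W$.

Since $\partial Y$ crosses $c$, the sides $t^jY$ are pairwise distinct, and so are their images under $\varphi$. By (P3), there are $j$ and $W$ such that $D(t^jY)$ cuts $W$ and
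\[d_W(D(t^jY))>M+\kappa(\#E+1).\]
We prove the following by induction on $i<\#E$. If $X\in E$ is joined to $Y$ by $i$ links in $E$, then $D(t^jX)$ cuts $W$ and
\begin{equation}\label{large}
d_W(D(t^jX))>M+\kappa(\#E+1-i).
\end{equation}

Suppose this holds for $X$. We first observe that, if $V\in E_0$ contains $X$ or is contained in $X$, then $D(V)$ does not cut $W$. Indeed, $V=t^jV$ is comparable with $t^jX$, so $D(V)$ misses $D(t^jX)$ by Lemma \ref{phi}(i). If $D(V)$ cut $W$, then (P1) and \eqref{large} would give $d_W(D(V))>M$.

Now let $Z\in E$ be joined to $X$ by one of the chosen links. One of the witnesses, say $V$, is such that $V$ and $Z$ both contain $X$ or are both contained in $X$, and $\Stab(V)\cap\Stab(Z)<\Stab(X)$. The same then holds for $V$, $t^jZ$ and $t^jX$. We have just seen that $D(V)$ does not cut $W$. If $D(t^jZ)$ did not cut $W$ either, then Lemma \ref{phi}(ii) would show that every curve in $W$ misses $D(t^jX)$. This is false, so $D(t^jZ)$ cuts $W$. As it misses $D(t^jX)$, property (P1) gives \eqref{large} for $Z$ and $i+1$. The induction is complete.

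Applying the observation to $X=h_iY$ and $V=h_iP$, we see that no $D(h_iP)$ cuts $W$. Any curve in $W$ is therefore as required.
\end{proof}

\subsection{Proof of tautness}
For each basic curve $c$, fix a side $P$ as in Lemma \ref{links}. Let $\Phi_x(c)$ be the boundary of the possibly disconnected surface spanned by the multicurves $\partial\varphi_x(hP)$, $h\in G_c$. It is a non-empty multicurve by Proposition \ref{nonfilling}, and it depends measurably on $x$. Since $\G(c)<G_c$, equation \eqref{equiv} shows that, on a set where $\Phi_x(c)$ is constant,
\begin{equation}\label{curve}
[\G(c)]\subset[\La(\Phi_x(c))]'.
\end{equation}
Exchanging the two groups, we define $\Psi_x(d)$ in the same way for the basic curves $d$ of $S'$.

\begin{lem}\label{near}
The following hold for almost every $x$ and every middle side $Y$ of $S$.
\begin{enumerate}
\item[(i)] If a basic curve $c$ misses $\partial Y$, then $\Phi_x(c)$ misses $\partial\varphi_x(Y)$.
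\item[(ii)] If a basic curve $d$ misses $\partial\varphi_x(Y)$, then $\Psi_x(d)$ misses $\partial Y$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), one of $\G_Y$ and $\G_{Y^c}$ fixes $c$, say the first. By Proposition \ref{sides} and \eqref{curve}, locally $[\La_{\varphi_x(Y)}]'\subset[\La(\Phi_x(c))]'$. By (G0), $\Phi_x(c)$ is preserved by an element that is pseudo-Anosov on $\varphi_x(Y)$. So it misses $\partial\varphi_x(Y)$. The proof of (ii) is the same, reading the equalities of Proposition \ref{sides} from right to left.
\end{proof}

Let $\cb$ be the bipartite graph whose vertices are the basic curves and the middle sides of $S$, with $c$ adjacent to $Y$ when $c$ misses $\partial Y$.

\begin{lem}\label{graph}
There is a constant $C$ such that any two basic curves at distance $l$ in $\cc(S)$ are at distance at most $Cl$ in $\cb$.
\end{lem}

\begin{proof}
We first show that $\cb$ is connected. Every middle side is adjacent to a basic curve. Every basic curve is adjacent to a middle side, by Lemma \ref{links}. If $c$ is adjacent to $Y$, then the stabilizer of their component contains $\Stab(c)$ and $\Stab(Y)$.

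Suppose $g\geq 1$, and take $c$, $P$ and $y_0$ as in Case 1 of Lemma \ref{links}. The twist $t_{y_0}$ preserves $P$, and $\Stab(c)$ induces all permutations of the punctures. So $\Stab(c)$ and $\Stab(P)$ generate $\Mod(S)$, by (D1). Hence all non-separating curves lie in one component. Every multicurve misses a non-separating curve, so this component contains all middle sides, and thus all of $\cb$.

Suppose $g=0$, and place the punctures on a line. Let $c$ surround the first two. Let $Y$ be the round disc containing the first $\lfloor n/2\rfloor\geq 3$ of them. Each standard half twist preserves $c$ or $Y$, so again $\cb$ is connected.

There are finitely many $\Mod(S)$-orbits of pairs of disjoint basic curves. Hence such pairs are at bounded distance in $\cb$. Now let $v_0,\dots,v_l$ be a path in $\cc(S)$ with basic endpoints. For each $i<l$, choose a basic curve $c_i$ missing $v_i$ and $v_{i+1}$. Suppose that $c_{i-1}$ and $c_i$ cross. If $v_i$ is basic, it misses both. Otherwise $v_i$ is separating and they lie on the same side of it, so a basic curve on the other side misses both. We obtain a path of basic curves from $v_0$ to $v_l$ of length at most $2l$, and the lemma follows.
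\end{proof}

\begin{proof}[Proof of Theorem \ref{taut}]
We first work with the groupoid $\cg$. Consider the map that sends a basic curve $c$ to $\Phi_x(c)$, and a middle side $Y$ to $\partial\varphi_x(Y)$. By Lemma \ref{near}(i), it sends adjacent vertices of $\cb$ to multicurves that miss each other. By Lemma \ref{graph}, $\Phi_x$ is coarsely Lipschitz on basic curves, for the metrics of $\cc(S)$ and $\cc(S')$. Every curve misses a basic curve, so $\Phi_x$ extends to a coarsely Lipschitz map $\cc(S)\to\cc(S')$. The same holds for $\Psi_x$.

Given a basic curve $c$, choose a middle side $Y$ adjacent to it in $\cb$, and a basic curve $d$ missing $\partial\varphi_x(Y)$. By Lemma \ref{near}, $\Phi_x(c)$ is within distance $2$ of $d$, and $\Psi_x(d)$ is within distance $2$ of $c$. So $\Psi_x\Phi_x$ is at bounded distance from the identity. By symmetry, so is $\Phi_x\Psi_x$. Thus $\Phi_x$ is a quasi-isometry.

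By Theorem \ref{RS} and Lemma \ref{middle}(iii), we may identify $S$ with $S'$. There is then a unique $h_x\in\Mod^*(S)$ such that the distance between $\partial\varphi_x(Y)$ and $h_x\partial Y$ is bounded over all middle sides $Y$. The map $x\mapsto h_x$ is measurable, since $\Mod^*(S)$ and the set of sides are countable. Uniqueness and \eqref{equiv} give
\begin{equation}\label{cocycle}
\rho'(\mathsf g)=h_{r(\mathsf g)}\,\rho(\mathsf g)\,h_{s(\mathsf g)}^{-1}\qquad\text{for almost every }\mathsf g\in\cg.
\end{equation}

Now let $\G$, $\La$ and $\Sigma$ be as in the statement. The groups $\G_0=\G\cap\Mod(S;3)$ and $\La_0=\La\cap\Mod(S';3)$ are ample of the same type, and $\Sigma$ is a $(\G_0,\La_0)$-coupling. As in the proof of \cite[Theorem 4.3]{CK15}, choose fundamental domains for $\G_0$ and $\La_0$ whose intersection $A$ meets almost every orbit of $\G_0\times\La_0$. The triples $(\gamma,\lambda,x)$ with $x\in A$ and $(\gamma,\lambda)x\in A$ form a groupoid $\cg$ as in Section \ref{sec-gpd}, where $\rho$ and $\rho'$ are the first two coordinates. By \eqref{cocycle}, the formula
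\[F((\gamma,\lambda)x)=\gamma h_x^{-1}\lambda^{-1}\qquad(\gamma\in\G_0,\ \lambda\in\La_0,\ x\in A)\]
gives a well-defined $(\G_0\times\La_0)$-equivariant map $F\colon\Sigma\to\Mod^*(S)$.

Let $F_1$ be another such map. Then $z\mapsto F_1(z)F(z)^{-1}$ descends to $\Sigma/\La_0$. Its distribution is a finite measure on $\Mod^*(S)$ that is invariant under conjugation by $\G_0$. By Lemma \ref{middle}(iii), it is concentrated at the identity, so $F_1=F$.

Finally, let $(\gamma,\lambda)\in\G\times\La$. Since $\G_0$ and $\La_0$ are normal subgroups, the map $z\mapsto\gamma^{-1}F((\gamma,\lambda)z)\lambda$ is also $(\G_0\times\La_0)$-equivariant. So it equals $F$, and $F$ is $(\G\times\La)$-equivariant.
\end{proof}

\section{Applications to $ME$ and $OE$ superrigidity}\label{sec-me}

The passage from tautness to superrigidity is due to Furman \cite{Fu99a,Fu99b}. We use it in the form of \cite[Theorem 3.5]{Ki11}. Let $\G$ be taut relative to a countable group $G$, and let $\Sigma$ be a coupling of $\G$ with an arbitrary countable group $\La$. Then there are a homomorphism $\pi\colon\La\to G$ and a measurable map $F\colon\Sigma\to G$ such that
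\begin{equation}\label{furman}
F((\gamma,\lambda)z)=\gamma F(z)\pi(\lambda)^{-1}.
\end{equation}

\begin{theorem}\label{superrigid}
Let $\G<\Mod^*(S)$ be ample. Every countable group measure equivalent to $\G$ has a homomorphism to $\Mod^*(S)$ with finite kernel and with image commensurable with $\G$. Every free, ergodic, p.m.p.\ action of $\G$ is stably $OE$-superrigid.
\end{theorem}

\begin{proof}
We recall the standard argument. By Theorem \ref{taut}, each $(\G,\La)$-coupling $\Sigma$ has maps $\pi$ and $F$ as in \eqref{furman}, with $G=\Mod^*(S)$. After conjugating $\pi$ and translating $F$, we may assume that the fiber $E$ of $F$ over the identity has positive measure. Put $\La_0=\pi^{-1}(\G)$ and $\G_0=\pi(\La_0)$.

The $\G$-translates of $E$ are disjoint, so $E$ has finite measure. The group $\ker\pi$ preserves $E$ and has a fundamental domain, so it is finite. As $\lambda$ runs over representatives of $\La/\La_0$, the sets $(1,\lambda)E$ have disjoint images of equal positive measure in $\Sigma/\G$. Hence $\La_0$ has finite index in $\La$. In the same way, $\G_0$ has finite index in $\G$. This proves the first assertion.

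Two stably orbit equivalent free, ergodic, p.m.p.\ actions can be realized as the actions on $\Sigma/\La$ and $\Sigma/\G$, for an ergodic coupling $\Sigma$ \cite{Fu99b}. Then $\Sigma=(\G\times\La)E$. Let $\lambda\in\La_0$ act on $E$ by $(\pi(\lambda),\lambda)$. The action of $\La$ is induced from this action. The action of $\G$ is induced from the resulting action of $\G_0=\La_0/\ker\pi$ on $E/\ker\pi$. So the two actions are stably conjugate.
\end{proof}

By Lemma \ref{examples}, this proves Theorem \ref{A} and the first part of Theorem \ref{B}.

\begin{proof}[Proof of Theorem \ref{C}]
Given a coupling, Theorem \ref{taut} identifies the two surfaces and gives \eqref{furman} with $\pi$ the inclusion. The preceding proof shows that a conjugate of $\La$ is commensurable with $\G$. Conversely, commensurable groups are measure equivalent.
\end{proof}

The second part of Theorem \ref{B} is the following statement.

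\begin{prop}\label{sharp}
Let $S$ be closed, and let $Y$ be a side, not a pair of pants, with $|Y|\geq|S|/2$. Then some normal subgroup of $\Mod(S)$ fills $Y$ but is not $ME$-superrigid.
\end{prop}

\begin{proof}
Let $Y'$ be a translate of $Y$ whose boundary does not cut $Y$. Then $Y$ lies in $Y'$ or in $(Y')^c$. Comparing Euler characteristics, either $Y=Y'$, or $|Y|=|S|/2$ and $Y=(Y')^c$.

In the terminology of \cite{CMM21}, this says that $Y$ is $\Mod(S)$-overlapping when $|Y|>|S|/2$. When $|Y|=|S|/2$, it says the same of $Y\sqcup Y^c$, and then $Y^c$ is a translate of $Y$. Let $f$ be supported in $Y$ and pseudo-Anosov there. By \cite[Theorem 1.1]{CMM21}, the normal closure $N$ of a suitable power of $f$ is a free product of copies of $\mathbb F_\infty$ in the first case, and of $\mathbb F_\infty\times\mathbb F_\infty$ in the second. It moves $Y$, so it fills $Y$.

Replace each $\mathbb F_\infty$ by the free product of countably many copies of $\mathbb Z^2$. The resulting group is measure equivalent to $N$. Indeed, $\mathbb Z$ and $\mathbb Z^2$ have orbit equivalent free actions, and this property passes to direct and countable free products \cite{Ga05}. The new group has free abelian subgroups of larger rank than $N$ has, so it is not virtually isomorphic to $N$.
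\end{proof}

Since $N$ is not $ME$-superrigid, some of its free, ergodic, p.m.p.\ actions are not stably $OE$-superrigid either.

\section{Applications to $W^*$-superrigidity}\label{sec-w}

We use the following result \cite[Corollary 3.2]{CIK15}, stated also as \cite[Theorem 7.2]{CK15}. Suppose that there is a sequence of surjections
\[\G=\G_l\to\G_{l-1}\to\dots\to\G_0=\{1\}\]
in which every kernel is a non-elementary hyperbolic group or a non-amenable, non-trivial free product. Then for every free, ergodic, p.m.p.\ action of $\G$ on $X$, the algebra $L^\infty(X)$ is the unique Cartan subalgebra of $L^\infty(X)\rtimes\G$, up to unitary conjugacy. For such an action, stable $OE$-superrigidity implies stable $W^*$-superrigidity (see \cite[Section 1]{CK15}).

\begin{proof}[Proof of Corollary \ref{D}]
By Birman's exact sequence, $P$ is a normal subgroup of $\Mod(S_{g,n})$, and it contains all point-pushing maps. These move each of the following small sides:
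\begin{itemize}
\item a once-punctured handle, of type $(1,g-1,1)$, when $g\geq 3$ and $n\geq 3$;
\item a twice-punctured annulus, of type $(0,1,2)$, when $g=2$ and $n\geq 5$;
\item a disc with three punctures, when $g=0$ and $n\geq 7$.
\end{itemize}
So $\G$ is ample by Lemma \ref{examples}(i). By Theorem \ref{superrigid}, all its free, ergodic, p.m.p.\ actions are stably $OE$-superrigid.

Forgetting the punctures one at a time gives surjections $P=P_l\to\dots\to P_0=\{1\}$. Each kernel $F_j$ is a non-abelian free group or a closed surface group of genus at least $2$. Let $\G_j$ be the image of $\G$ in $P_j$. It contains a term of the derived series of $P_j$. Hence the kernel $\G_j\cap F_j$ of $\G_j\to\G_{j-1}$ contains a term of the derived series of $F_j$. This kernel is therefore a non-abelian free group or a closed surface group of genus at least $2$. The result quoted above applies, and the corollary follows.
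\end{proof}

\end{document}
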